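\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{te}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{ex}{Example}[section]
\newcommand{\proof}{\noindent{\it Proof}. }
\def\IR{\mathbb R}\def\IC{\mathbb C}\def\IZ{\mathbb Z}\def\IE{\mathbb E}
\def\fa{\mathfrak a}\def\CH{\mathcal H}\def\CL{\mathcal L}
\def\CD{\mathcal D}\def\CF{\mathcal F}\def\CM{\mathcal M}
\def\<{\langle}\def\>{\rangle}
\def\la{\lambda}\def\ph{\varphi}
\def\ul{\underline{\ell}}\def\ula{\underline{\lambda}}\def\un{\underline{n}}

\title{\bf Positive Transfer of Whittaker Functions\\ and\\
Archimedean Langlands Functoriality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that Langlands functoriality acts on Archimedean class one
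Whittaker functions by positive kernels. Let $H\to G$ be any homomorphism of
connected complex reductive dual groups with finite kernel. Then a $G$-Whittaker
function whose spectral parameter comes from $H$ is an integral of $H$-Whittaker
functions against a unique positive measure independent of the parameter. This
measure is jointly log-concave in its two arguments, and its tropical limit is
the Duistermaat--Heckman branching measure. The proof identifies equivariant
volumes of affine Schubert varieties with exponential moments of the Whittaker
process, and then applies a vanishing theorem for the pair of loop groups. As a
consequence, the local $L$-factor attached to any representation of the dual
group is the eigenvalue of a positive Baxter operator.
\end{abstract}

\section{Introduction}

Gerasimov and Lebedev \cite{GL} compared three kinds of Whittaker functions: the
non-Archimedean ones, the Archimedean ones, and a common degeneration of both,
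which they called elementary and which lives over the tropical semifield. They
suggested that Langlands functoriality should be easier to approach in the
elementary setting. In this paper we study functoriality for Whittaker functions
in the Archimedean setting itself, and obtain the elementary statement as a limit.

Let $\ph:H\to G$ be a homomorphism of dual groups with finite kernel. Over a
$p$-adic field, unramified Whittaker functions are characters of the dual group
\cite{Sh}, \cite{CS}. Functoriality therefore expresses a $G$-Whittaker function
as a sum of $H$-Whittaker functions, and the coefficients are branching
multiplicities. Elementary Whittaker functions are equivariant volumes of
coadjoint orbits. For them the sum becomes an integral against the measure of
Heckman \cite{He}, which is positive, has convex support \cite{Ki} and is
log-concave \cite{Ok}. In both cases positivity is evident, because the Whittaker
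function is attached to an object on which $G$ acts, and the action can be
restricted to $H$.

Over $\IR$ the corresponding relation is
\begin{equation}\label{intro}
\Psi^G_{\ph\nu}(x)=\int\Psi^H_\nu(y)\,K_\ph(x,dy).
\end{equation}
The Plancherel theorem gives $K_\ph$ as an oscillatory integral of Mellin--Barnes
type, and this formula says nothing about its sign. Positivity is known when the
kernel has been computed explicitly. This covers the Givental recursion for
$GL_n$ \cite{Giv}, \cite{GKLO}, the recursions for classical groups \cite{GLO1},
and the Levi and diagonal embeddings, which are governed by geometric crystals
\cite{BK}, \cite{Ch1}. For a general homomorphism no such description is
available. Already the tensor product $GL_m\times GL_n\to GL_{mn}$ and the
symmetric powers of $GL_n$ have Kronecker and plethysm coefficients as their
$p$-adic kernels. We know of no earlier result on the sign of $K_\ph$ for general
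$\ph$.

Our main result (Theorem \ref{Main}) states that \eqref{intro} holds for every
$\ph$ with a unique positive measure $K_\ph$, and that $K_\ph(x,dy)\,dx$ is
log-concave. If ${\rm Lie}(H)$ contains no non-zero ideal of ${\rm Lie}(G)$, the
kernel is a strictly positive real analytic function. These are Archimedean
counterparts of the theorems of Heckman, Kirwan and Okounkov. We do not obtain a
finite-dimensional superpotential for $K_\ph$, nor a combinatorial branching rule.

The proof supplies the missing object with a $G$-action. We show that volumes of
Schubert varieties in the affine Grassmannian of $G$, equivariant under the torus
and the loop rotation, are exponential moments of the Whittaker process of
O'Connell \cite{OC} and Chhaibi \cite{Ch1}, \cite{Ch2}. It follows that every
Whittaker function is a limit of such volumes (Theorem \ref{Limit}). A Schubert
variety can be restricted to an Iwahori subgroup of the loop group of $H$ and then
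induced to the whole loop group. The induction has no higher cohomology, so its
multiplicities are non-negative. A suitable sum of these multiplicities over the
fundamental alcove becomes an integral against the Plancherel measure of the Toda
chain of $H$.

Several ingredients are adapted from earlier work. Without loop rotation, the
recursion for volumes in Section 3 is due to Baumann, Kamnitzer and Knutson
\cite{BKK}. The relation between the loop rotation and the quantum Toda chain
goes back to Bezrukavnikov and Finkelberg \cite{BF}. The vanishing argument
follows the Bott--Samelson method of Kumar \cite{Ku} and Mathieu \cite{Ma}; a
comparable condition on $\rho_H$ and $\rho_G$ occurs in \cite{vdK}. We derive
log-concavity from a semigroup of valuations, as in \cite{Ok}, \cite{KK}.

The paper is organized as follows. Section 2 collects the known results on
Whittaker functions that we use. In Section 3 we express Whittaker functions
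through volumes of affine Schubert varieties. In Section 4 we prove that integrals
of these volumes against the Plancherel measure of $H$ are non-negative and
log-concave. Section 5 contains the functoriality theorem and its application to
Baxter operators. In Section 6 we pass to the tropical limit.

\section{Whittaker functions and the Whittaker process}

In this Section we fix notation, prove two estimates, and state the Plancherel
theorem and the geometric Pitman theorem.

Let $G$ be a connected complex reductive group with maximal torus $T$, and let
$\fa=X_*(T)\otimes\IR$. We denote by $\beta_1,\ldots,\beta_N\in\fa^*$ the positive
roots, by $\rho$ their half sum, by $\alpha_j^\vee\in\fa$ the simple coroots, and
by $W$ the Weyl group. Let $Q^\vee$ be the coroot lattice and $Q^\vee_+$ its
dominant part. We fix a $W$-invariant inner product $(\,,)$ on $\fa$, use it to
identify $\fa$ with $\fa^*$ when convenient, and put
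$$
x_j=\<x,\alpha_j^\vee\>,\qquad g_t(\nu)=e^{-t(\nu,\nu)/2},\qquad
m(\nu)=\sum_k|\beta_k(\nu)|.
$$
An index $G$ or $H$ is added when two groups are present.

The group $G$ plays the role of the dual group. The class one Whittaker function of
the split real form of $G^\vee$, with spectral parameter $\nu\in\fa_\IC$ and
argument $x\in\fa^*$, is
\begin{equation}\label{Psi}
\Psi_\nu(x)=e^{\imath\<x,\nu\>}\int_{\IR_{>0}^N}\prod_k t_k^{\imath\beta_k(\nu)}
\exp\Big(-\sum_kt_k-\sum_je^{-x_j}F_j(t)\Big)\prod_k\frac{dt_k}{t_k}.
\end{equation}
Here the $t_k$ are Lusztig coordinates on the totally positive part of a maximal
unipotent subgroup of $G^\vee$. Each $F_j$ is a Laurent polynomial with
non-negative coefficients, homogeneous of degree $-1$; see \cite{GLO1}, \cite{Ri},
\cite{Ch1}, \cite{La}. The integral converges absolutely, is entire and
$W$-invariant in $\nu$, and satisfies
$$
\CH\Psi_\nu=\tfrac12(\nu,\nu)\Psi_\nu,\qquad \CH=-\tfrac12\Delta+U,\qquad
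U(x)=\tfrac12\sum_j(\alpha_j^\vee,\alpha_j^\vee)e^{-x_j}.
$$
The function $\Psi$ depends only on the Lie algebra of $G$ and is multiplicative
for products of groups. For $GL_n$ it is the Givental integral of \cite{GL} at
$\hbar=1$.

\begin{lem}\label{Bounds}
(i) The function $\Psi_0$ is positive and log-concave, and $|\Psi_\nu|\le\Psi_0$
for real $\nu$. Locally uniformly in complex $\nu$ one has
$|\Psi_\nu(x)|\le Ce^{C|x|}$.

\noindent(ii) Let $0<\delta<\pi/4$. For real $\nu$, the function $\Psi_\nu$ extends
holomorphically to $|{\rm Im}\,x_j|\le\delta$, where
\begin{equation}\label{rot}
|\Psi_\nu(x)|\le e^{|\nu||{\rm Im}\,x|-(\pi/2-2\delta)m(\nu)}\,
\Psi_0({\rm Re}\,x-2\rho\log\sin\delta).
\end{equation}
\end{lem}

\proof At $\nu=0$ the integrand is log-concave in $(x,\log t)$, so $\Psi_0$ is
log-concave by Pr\'ekopa's theorem. If ${\rm Im}\,\nu=-\eta$, then
$|\Psi_\nu|\le\Psi_{-\imath\eta}$, and the latter is $W$-invariant and log-convex
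in $\eta$. It is therefore enough to bound it for finitely many regular dominant
$\eta$. Omitting the $F_j$ gives the bound
$e^{\<x,\eta\>}\prod_k\Gamma(\beta_k(\eta))$.

For (ii) we may take $\nu$ dominant. Substitute $t\to e^{\vartheta}t$ in
\eqref{Psi} and continue analytically to $\vartheta=\imath(\pi/2-2\delta)$. The
monomial contributes $e^{-(\pi/2-2\delta)m(\nu)}$. Each term of the potential has
real part at least $\sin\delta$ times its value at $\vartheta=0$,
${\rm Im}\,x=0$. Rescaling $t$ by $\sin\delta$ gives \eqref{rot}. $\Box$

Taking $\delta=(2+|\nu|)^{-1}$ we obtain, for real $x$ and $\nu$,
\begin{equation}\label{decay}
|\Psi_\nu(x)|\le C_x(1+|\nu|)^Ce^{-\pi m(\nu)/2}.
\end{equation}
The Plancherel, or Sklyanin, measure on $\fa$ is
$$
d\sigma(\nu)=\frac{1}{(2\pi)^{\dim\fa}|W|}\prod_k
\frac{\beta_k(\nu)\sinh\pi\beta_k(\nu)}{\pi}\,d\nu .
$$

\begin{te}[\cite{STS}, \cite{Wa}]
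The map $\CF h(\nu)=\int h(x)\Psi_\nu(x)dx$ extends to a unitary operator
$L^2(\fa^*)\to L^2(\fa,\sigma)^W$ which takes $\CH$ to multiplication by
$(\nu,\nu)/2$.
\end{te}

Let $p_t(x,y)=\int g_t(\nu)\overline{\Psi_\nu(x)}\Psi_\nu(y)d\sigma(\nu)$ be the
kernel of $e^{-t\CH}$. By the Feynman--Kac formula it equals the free heat kernel
times the expectation of $\exp(-\int U)$ along a Brownian bridge. It\^o's formula
and Lemma \ref{Bounds}(i) give
$\int p_t(x,y)\Psi_\nu(y)dy=g_t(\nu)\Psi_\nu(x)$ for all complex $\nu$.

Now let $G$ be semisimple. Put $f=\frac12\sum_j(\alpha_j^\vee,\alpha_j^\vee)f_j$,
where the $f_j$ are Chevalley generators of ${\rm Lie}(G^\vee)$. For
$\la\in Q_+^\vee$ let $E_\la$ be the irreducible representation of $G^\vee$ with
highest vector $v_\la$. Let $v_\la^*$ be the coordinate along the lowest vector
$\bar w_0v_\la$, where $\bar w_0$ is the standard lift of the longest element of
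$W$. For a continuous path $b$ in $\fa^*$ with $b_0=0$, let $\gamma_t\in G^\vee$
solve $d\gamma_t=\gamma_t\circ(f\,dt+db_t)$, $\gamma_0=1$. The geometric Pitman
transform $X_t(b)\in\fa^*$ is defined by
$e^{\<X_t,\la\>}=v_\la^*(\gamma_tv_\la)$ for all $\la$. Explicitly,
\begin{equation}\label{Dyson}
e^{\<X_t(b),\la\>}=\sum_{\eta_0,\ldots,\eta_r}c_{\eta_0\ldots\eta_r}
\int_{0<s_1<\cdots<s_r<t}\exp\Big(\sum_{k=0}^r\<b_{s_{k+1}}-b_{s_k},\eta_k\>\Big)ds .
\end{equation}
Here $r=2\<\rho,\la\>$, $s_0=0$ and $s_{r+1}=t$. The sum is over chains of weights
$w_0\la=\eta_0,\ldots,\eta_r=\la$ of $E_\la$ whose steps are simple coroots. The
number $c_{\eta_0\ldots\eta_r}$ is the contribution of the chain to
$v_\la^*(f^rv_\la)$. It is non-negative, as one sees in the basis of cycles used in
Section 3.

\begin{te}[\cite{Ch1}, \cite{Ch2}; \cite{OC} in type $A$]\label{Pitman}
Let $b$ be a standard Brownian motion. Then $X_t=X_t(b)$, $t>0$, is a Markov process
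with transition density $\Psi_0(x)^{-1}p_t(x,y)\Psi_0(y)$, and for real $\nu$
$$
\IE\big[e^{\imath\<b_t,\nu\>}\,\big|\,X_s,\ s\le t\big]=\Psi_\nu(X_t)/\Psi_0(X_t).
$$
\end{te}

We write the law of $X_\ell$ as $\Psi_0(x)\theta_\ell(dx)$.

\section{Whittaker functions as volumes of affine Schubert varieties}

In this Section $G$ is semisimple and simply connected, and short coroots have
squared length $2$. We compute the equivariant volumes of affine Schubert varieties
and recover the Whittaker function from them.

Let $\hat G$ be the affine Kac--Moody group of $G$. It has one central $\IC^*$ for
each simple factor and a single loop rotation. We write its weights as triples
$(\kappa,\mu,d)$. The level $\kappa$ is a $W$-invariant bilinear form on $\fa$, the
finite part $\mu$ lies in $\fa^*$, and $d$ is the coefficient of the null root. Let
$\Lambda_0=((\,,),0,0)$, and let $L(\Lambda)$ denote the integrable module of
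highest weight $\Lambda$.

The affine Grassmannian ${\rm Gr}\subset\mathbb P(L(\Lambda_0))$ carries the bundle
$\CL=\mathcal O(1)$. We label its torus fixed points by $\eta\in Q^\vee$ so that the
line $\eta$ has weight $((\,,),\eta,-|\eta|^2/2)$. We specialize the equivariant
parameters so that a weight takes the value $\imath\<\mu,\nu\>-d$, and the
equivariant Chern class $\omega$ of $\CL$ restricts at $\eta$ to
$$
\omega_\eta(\nu)=\imath(\eta,\nu)+|\eta|^2/2 .
$$
For $\la\in Q_+^\vee$ let $Y_\la$ be the closure of the $G[[t]]$-orbit of $\la$.
For $\ula=(\la_1,\ldots,\la_k)$ let
$Y_{\ula}=Y_{\la_1}\tilde\times\cdots\tilde\times Y_{\la_k}\subset{\rm Gr}^k$ be the
convolution variety. Let $\omega^{(j)}$ be the pull-back of $\omega$ from the
$j$-th copy of ${\rm Gr}$. The equivariant volume is
$$
V_{\ula,\ul}(\nu)=\int_{Y_{\ula}}\exp\big(\ell_1\omega^{(1)}+\cdots+\ell_k\omega^{(k)}\big),
\qquad\ell_j\ge0 .
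$$
It is entire and $W$-invariant in $\nu$. We put $|\ul|=\sum_j\ell_j$.

\begin{prop}\label{Moment}
For $\la\in Q_+^\vee$ and $\ell>0$,
\begin{equation}\label{moment}
g_\ell(\nu)V_{\la,\ell}(\nu)=\int e^{\<x,\la\>}\Psi_\nu(x)\,\theta_\ell(dx).
\end{equation}
\end{prop}

\proof We use the geometric Satake equivalence in the form of
\cite[\S\S4--5]{BKK}, with our labelling of the fixed points. The
Mirkovi\'c--Vilonen cycles in $Y_\la$ are stable under the torus and the loop
rotation, and they form a perfect weight basis of $E_\la$. The cycle $Y_\la$ is
$v_\la$, and by perfectness the point $w_0\la$ is $\bar w_0v_\la$. A cycle $Z$ of
weight $\eta$ contains the point $\eta$. The coordinate along the line $\eta$ is an
eigensection of $\CL$, and its divisor on $Z$ is $f\cdot Z$.

Hence $\omega\cap[Z]=\omega_\eta[Z]+[f\cdot Z]$ in equivariant homology. Let
$\Omega$ be the operator on $E_\la$ equal to $\omega_\eta(\nu)$ in weight $\eta$.
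Then
$$
V_{\la,\ell}(\nu)=v_\la^*\big(e^{\ell(f+\Omega)}v_\la\big).
$$
Now let $\nu$ be real. Multiply \eqref{Dyson}, at $t=\ell$, by
$e^{\imath\<b_\ell,\nu\>}$ and take the Brownian expectation. An interval of length
$s$ carrying the weight $\eta$ contributes $g_s(\nu)e^{s\omega_\eta(\nu)}$. The
result is the Dyson series of $g_\ell(\nu)\,v_\la^*(e^{\ell(f+\Omega)}v_\la)$. Thus
$$
g_\ell(\nu) V_{\la,\ell}(\nu)=\IE\,e^{\<X_\ell,\la\>+\imath\<b_\ell,\nu\>},
$$
and Theorem \ref{Pitman} gives \eqref{moment}. The measure $\theta_\ell$ has
Gaussian tails by Step 1 of the next proof, so the identity extends to complex
$\nu$. $\Box$

\begin{lem}\label{Conc}
For every $x\in\fa^*$ there are $\la(\ell)\in Q^\vee_+$ such that the probability
measures $\theta_\ell^x$ proportional to $e^{\<y,\la(\ell)\>}\theta_\ell(dy)$ have
the following property. If $h_\ell\to h$ locally uniformly as $\ell\to0$, with $h$
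continuous and $|h_\ell(y)|\le Ce^{C|y|}$, then
$\int h_\ell\,d\theta_\ell^x\to h(x)$.
\end{lem}

\proof {\it Step 1.} Call a Radon measure $\ell$-concave if its product with
$e^{|y|^2/2\ell}$ is log-concave. This property is preserved by vague limits
\cite{Bo} and by multiplication by log-concave functions. An $\ell$-concave
probability measure has covariance at most $\ell$ \cite{BL}. The same holds for all
its exponential tilts, so its centred Laplace transform is at most
$e^{\ell|\eta|^2/2}$.

Since $U$ is convex, the Feynman--Kac formula and Pr\'ekopa's theorem show that
$p_{\ell-s}(z,y)dy$ is $\ell$-concave for $0<s<\ell$. The conditional law of
$X_\ell$ given $(X_u)_{u\le s}$ is $\Psi_0(y)p_{\ell-s}(X_s,y)dy/\Psi_0(X_s)$. By
backward martingale convergence and Blumenthal's law, it tends almost surely to
$\Psi_0\theta_\ell$ along $s=1/n$. Therefore $\theta_\ell$ and $\Psi_0\theta_\ell$
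are $\ell$-concave. In particular $\Phi(\la)=\log\IE\,e^{\<X_\ell,\la\>}$ is smooth
and convex on $\fa$, with Hessian at most $\ell$.

{\it Step 2.} Let $\ell<1$ and $L=\log(1/\ell)$. We claim that on the closed dominant
chamber
\begin{equation}\label{est}
\Big|\,\ell\,\Phi(u/\ell)-\tfrac12|u|^2+2L\<\rho,u\>\Big|\le C(1+|u|)\log(2+|u|).
\end{equation}
By \eqref{Dyson}, $X_\ell$ has the law of $X_1(\sqrt\ell\,b)-2L\rho$. All weights of
$E_\la$ have length at most $|\la|$, so for $\la\in Q_+^\vee$
$$
\Phi(\la)\le\ell|\la|^2/2+\<X_1(0)-2L\rho,\la\>.
$$
Every dominant $\la$ is a convex combination of points of $Q^\vee_+$ at bounded
distance from it. Convexity of $\Phi$ then gives the upper bound in \eqref{est}.

For the lower bound let $\pi_u$ be the path $s\mapsto su$. Formula \eqref{Dyson}
shows that $\<X_1(b),\la\>$ is convex in $b$. Restricting the integral to
$s_r\le(2+|u|)^{-1}$ gives
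$$
\<X_1(\pi_u),\la\>\ge(u,\la)-C|\la|\log(2+|u|).
$$
We use these two facts for fixed multiples of the fundamental coweights, and extend
them by linearity to all dominant $\la$. The Cameron--Martin formula and Jensen's
inequality give
$$
\log\IE\,e^{\<X_1(\sqrt\ell\,b),\la\>}\ge\<X_1(\pi_u),\la\>-|u|^2/2\ell .
$$
Taking $u=\ell\la$ completes the proof of \eqref{est}.

{\it Step 3.} By \eqref{est}, the function $\ell\Phi(u/\ell)-\<x,u\>$ attains its
minimum on the closed chamber at a point $u=2L\rho+o(L)$. For small $\ell$ this point
is interior, so $\nabla\Phi(u/\ell)=x$. Choose $\la(\ell)\in Q_+^\vee$ at bounded
distance from $u/\ell$. The probability measure $P_\ell$ proportional to
$\Psi_0\theta_\ell^x$ then has mean $x+O(\ell)$ and covariance at most $\ell$. Hence
$P_\ell\to\delta_x$.

Let $a_\ell$ be the mean of $\theta_\ell^x$, and suppose that
$|a_\ell-x|\ge4\epsilon$ along a sequence. Let $B$ be the $\epsilon$-ball around $x$.
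Let $B'$ be the $\epsilon$-ball around the point of $[x,a_\ell]$ at distance
$3\epsilon$ from $x$. For small $\ell$ the $\epsilon$-ball around $a_\ell$ has mass
at least $1/2$, so log-concavity gives $\theta_\ell^x(B')\ge\theta^x_\ell(B)/2$. The
function $\Psi_0$ is bounded above and below near $x$, so
$P_\ell(B')\ge cP_\ell(B)$ with $c>0$. This contradicts $P_\ell\to\delta_x$. Thus
$a_\ell\to x$, and the bound on the Laplace transform in Step 1 finishes the proof.
$\Box$

Combining Proposition \ref{Moment} with Lemma \ref{Conc} we obtain the following.

\begin{te}\label{Limit}
For every $x\in\fa^*$ and $\nu\in\fa_\IC$,
$$
\frac{\Psi_\nu(x)}{\Psi_0(x)}=\lim_{\ell\to0}
\frac{V_{\la(\ell),\ell}(\nu)}{V_{\la(\ell),\ell}(0)} .
$$
\end{te}

To prove log-concavity we shall also need convolution varieties with three factors.
We write $e^\la$ for multiplication by $e^{\<x,\la\>}$.

\begin{prop}\label{Three}
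Let $R=e^{-\ell_2\CH}e^{\la_2}e^{-\ell_1\CH}e^{\la_1}$. Then
\begin{equation}\label{three}
g_{|\ul|}(\nu)V_{\ula,\ul}(\nu)=
\int e^{\<x,\la_3\>}(R\Psi_\nu)(x)\,\theta_{\ell_3}(dx).
\end{equation}
\end{prop}

\proof Let $\varepsilon_{\la,\eta}(\nu)$ be the equivariant multiplicity of $Y_\la$
at $\eta$. Define a difference operator by
$$
\CD_\la F(\nu)=\sum_\eta\varepsilon_{\la,\eta}(\nu)F(\nu-\imath\eta).
$$
The fibre of $Y_{\ula}\to Y_{\la_1}$ over $\eta$ is the convolution variety of the
remaining factors, with $\nu$ replaced by $\nu-\imath\eta$ and each class
$\omega^{(j)}$ shifted by $\omega_\eta(\nu)$. Also
$g_\ell(\nu)e^{\ell\omega_\eta(\nu)}=g_\ell(\nu-\imath\eta)$. Localization gives,
for generic $\nu$,
$$
g_{|\ul|}V_{\ula,\ul}=\CD_{\la_1}g_{\ell_1}\CD_{\la_2}g_{\ell_2}\cdots\CD_{\la_k}g_{\ell_k}.
$$
The map $Y_{(\la,\la')}\to Y_{\la+\la'}$ is birational, so
$\CD_\la\CD_{\la'}g_\ell=\CD_{\la+\la'}g_\ell$. Put $\la'=\la(\ell)$, use
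\eqref{moment} on both sides, and apply Lemma \ref{Conc}. We get
\begin{equation}\label{dual}
\CD_\la\Psi_\nu(x)=e^{\<x,\la\>}\Psi_\nu(x).
\end{equation}
Thus on Whittaker functions $\CD_\la$ acts as $e^\la$, and $g_\ell$ acts as
$e^{-\ell\CH}$. Operators in $\nu$ commute with operators in $x$. Applying
$\CD_{\la_1}g_{\ell_1}\CD_{\la_2}g_{\ell_2}$ to \eqref{moment} for
$(\la_3,\ell_3)$ gives \eqref{three} for generic $\nu$, and hence for all $\nu$.
$\Box$

Equation \eqref{dual} is a form of the dual Toda equations; compare \cite{Ba},
\cite{vDE}.

\section{Restriction of volumes to a subgroup}

We keep the assumptions on $G$ from Section 3. Let $H=H'\times Z$, where $H'$ is
semisimple and simply connected and $Z$ is a torus. Let $\ph:H\to G$ be any
homomorphism with $\ph(T_H)\subset T_G$, and let $(\,,)_\ph$ be the pull-back of the
inner product to $\fa_H$. The aim of this Section is the following statement.

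\begin{prop}\label{Pos}
Fix $\ula$ and a positive definite $W_H$-invariant form $\kappa$ on $\fa_H$. The
function
$$
J(\xi,\ul)=\int_{\fa_H}e^{\imath\<\xi,\nu\>}\,V_{\ula,\ul}(\ph\nu)\,
e^{-\kappa(\nu,\nu)/2}\,d\sigma_H(\nu)
$$
is non-negative and log-concave on the convex set where $\xi\in(\fa_H^*)^{W_H}$,
all $\ell_j>0$, and $\kappa-|\ul|(\,,)_\ph$ is positive definite.
\end{prop}

The volume does not depend on the Borel subgroup used to label the
$G[[t]]$-orbits. We may therefore choose the positive roots of $G$ so that
$\ph(\rho_H^\vee)$ is dominant. Put $\hat H=\hat H'\times Z$. Then $\ph$ induces
$\hat\ph:\hat H\to\hat G$, which respects the triangular decompositions and in
particular the Iwahori subgroups $\hat B_H$ and $\hat B_G$. On either affine flag
variety, let $\mathcal O(\Lambda)$ be the line bundle with fibre $\IC_{-\Lambda}$ at
the base point. It is nef when $\Lambda$ is dominant. We denote the affine Weyl
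vectors by $\hat\rho_H$ and $\hat\rho_G$.

Each $Y_{\la_j}$ is the closure of an Iwahori orbit. Concatenating reduced words for
these orbits gives a Bott--Samelson variety $S$, with a birational
$\hat B_G$-equivariant map $S\to Y_{\ula}$. Let $D=\dim S$. For
$\un\in\IZ_{\ge0}^k$ let $\CL^{\un}$ be the pull-back of
$\CL^{n_1}\boxtimes\cdots\boxtimes\CL^{n_k}$ to $S$. For a dominant integral weight
$\Lambda$ of $\hat H$ consider the finite-dimensional $\hat B_H$-module
$$
M=\IC_\Lambda\otimes H^0(S,\CL^{\un})^* .
$$
Let $\CM^*$ be the bundle on $\hat H/\hat B_H$ with fibre $M^*$.

\begin{lem}\label{Van}
One has $H^{>0}(S,\CL^{\un})=0$. If
$\Lambda+\hat\rho_H-\hat\ph^*\hat\rho_G$ is dominant, then $H^{>0}(X,\CM^*)=0$ for
every Schubert variety $X\subset\hat H/\hat B_H$.
\end{lem}

\proof Let $\tilde S$ be an iterated $\mathbb P^1$-bundle with a section at each
step, and let $\partial$ be the sum of the pull-backs of these sections. This is a
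simple normal crossing divisor. By induction on the number of steps, some
combination $E$ of its components, with all coefficients positive, is ample. If $A$
is a nef divisor, write $\partial+A=(\partial-\epsilon E)+(A+\epsilon E)$ with
small $\epsilon>0$. The Kawamata--Viehweg theorem gives
\begin{equation}\label{KV}
H^{>0}(\tilde S,K_{\tilde S}+\partial+A)=0 .
\end{equation}

Let $q:S\to\hat G/\hat B_G$ be the product map. There is an equivariant isomorphism
\cite[\S8.1]{Ku}
$$
K_S(\partial)\simeq q^*\mathcal O(-\hat\rho_G)\otimes\IC_{-\hat\rho_G}.
$$
The character is fixed by the fact that the torus acts trivially on the fibre of
$K_S(\partial)$ at the base point. Now \eqref{KV} gives the first assertion.

Let $S_X\to X$ be a Bott--Samelson resolution, and let $\tilde S\to S_X$ be the
bundle with fibre $S$ associated with the action of $\hat B_H$ through $\hat\ph$. It
has product maps $p$ to $\hat H/\hat B_H$ and $q$ to $\hat G/\hat B_G$. The bundle
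$\CL^{\un}$ extends to $\tilde S$ as a pull-back from ${\rm Gr}^k$, and is nef
there. The formulas for $K_S$ and $K_{S_X}$ give
$$
K_{\tilde S}(\partial)\simeq p^*\mathcal O(\hat\ph^*\hat\rho_G-\hat\rho_H)\otimes
q^*\mathcal O(-\hat\rho_G).
$$
By the hypothesis on $\Lambda$, the bundle $p^*\mathcal O(\Lambda)\otimes\CL^{\un}$
is the product of $K_{\tilde S}(\partial)$ and a nef bundle. So its higher
cohomology vanishes by \eqref{KV}. Its derived direct image on $S_X$ is the
pull-back of $\CM^*$, by the first assertion. Finally, $S_X\to X$ is a rational
resolution \cite[\S8.2]{Ku}. $\Box$

Let $\hat e_j$ and $\hat\alpha_j^\vee$ be the raising Chevalley generators and the
simple coroots of $\hat H$, and let $\hat W$ be its Weyl group. For a dominant
weight $\chi$ put
$$
\Gamma(\Lambda,\un,\chi)=\big\{s\in(M^*)_{-\chi}\ :\
\hat e_j^{\,\<\chi,\hat\alpha_j^\vee\>+1}s=0\ \text{ for all }j\big\}.
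$$
We regard it as a subspace of $H^0(S,\CL^{\un})$.

\begin{lem}\label{Mult}
If $\Lambda+\hat\rho_H-\hat\ph^*\hat\rho_G$ is dominant, then
$$
\sum_{w\in\hat W}(-1)^{l(w)}\dim M_{w(\chi+\hat\rho_H)-\hat\rho_H}
=\dim\Gamma(\Lambda,\un,\chi).
$$
\end{lem}

\proof The spaces ${\rm Ind}^iM=\varinjlim_XH^i(X,\CM^*)^*$ are integrable modules,
and short exact sequences in $M$ give long exact sequences. We recall the
Borel--Weil--Bott theorem \cite[\S8.3]{Ku}, \cite{Ma}. Let $\chi'+\hat\rho_H$ have
positive level. If $\chi'+\hat\rho_H=w(\chi+\hat\rho_H)$ with $\chi$ dominant, then
${\rm Ind}^\bullet\IC_{\chi'}$ is $L(\chi)$ in degree $l(w)$. If there is no such
$\chi$, it is zero.

Filter $M$ by one-dimensional modules. By Lemma \ref{Van}, the alternating sum is
the multiplicity of $L(\chi)$ in the finite length module ${\rm Ind}^0M$. This module
is completely reducible \cite[Theorem 10.7]{Kac}. By Frobenius reciprocity the
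multiplicity equals $\dim{\rm Hom}_{\hat B_H}(M,L(\chi))$. The restricted dual of
$L(\chi)$ is generated under the $\hat e_j$ by its lowest vector $v$, with defining
relations $\hat e_j^{\<\chi,\hat\alpha_j^\vee\>+1}v=0$ \cite[\S10.4]{Kac}. So this
space of homomorphisms is $\Gamma(\Lambda,\un,\chi)$. $\Box$

\medskip
\noindent{\it Proof of Proposition \ref{Pos}}. By continuity we may assume that
$\kappa$ and the other parameters are rational. Products over $\alpha$ below run
over the positive roots of $H$, and $N_H$ is their number.

{\it Step 1: a sum over the alcove.} Extend any positive level $\kappa'$ of $\hat H$
to $\fa_H$ by using $\kappa$ on the centre, and view it as a map
$\fa_H\to\fa_H^*$. Put
$$
A(\kappa',\mu,d)=\exp\Big(-d-\tfrac12\<\mu,\kappa'^{-1}\mu\>\Big)
\prod_{\alpha}\sin\pi\alpha(\kappa'^{-1}\mu).
$$
The translation by $\eta\in Q^\vee_H$ sends $(\mu,d)$ to
$(\mu+\kappa'\eta,\ d-\<\mu,\eta\>-\kappa'(\eta,\eta)/2)$, and it preserves $A$. Thus
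$A$ is anti-invariant under $\hat W$. Dominant weights satisfy
$0\le\alpha(\kappa'^{-1}\mu)\le1$. So on the dominant weights of a fixed level, $A$
is non-negative and log-concave.

Let $\Lambda^0=(\kappa-|\ul|(\,,)_\ph,\zeta,0)$ be regular dominant, where the level
is restricted to $\fa_{H'}$. Take $(\Lambda,\un)=n(\Lambda^0,\ul)$ with $n$ large
and sufficiently divisible. Then Lemma \ref{Mult} applies and gives
\begin{equation}\label{sum}
\sum_{\chi}\dim M_\chi\ A\Big(\frac{\chi+\hat\rho_H}{n}\Big)=
\sum_{\chi\ {\rm dominant}}\dim\Gamma(\Lambda,\un,\chi)\
A\Big(\frac{\chi+\hat\rho_H}{n}\Big).
\end{equation}
We divide by $n^D$ and let $n\to\infty$ on each side.

{\it Step 2: the left side.} Rescale the weights of $H^0(S,\CL^{n\ul})^*$ by $1/n$
and give each the mass $n^{-D}$. By Lemma \ref{Van} and the equivariant
Riemann--Roch theorem, these measures converge to a compactly supported measure
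${\rm DH}$ in the variables $(\mu,d)\in\fa_H^*\times\IR$, with
$$
\int e^{\imath\<\mu,\nu\>-d}\,{\rm DH}=V_{\ula,\ul}(\ph\nu).
$$
The limit of the left side is $\int A(\kappa,\zeta+\mu,d)\,{\rm DH}$. The Weyl
denominator formula and a Gaussian integration give
$$
\int_{\fa_H}e^{\imath\<\mu,\nu\>-\kappa(\nu,\nu)/2}\prod_\alpha\sinh\pi\alpha(\nu)\,d\nu
=c\,\imath^{N_H}A(\kappa,\mu,0),
$$
where $c>0$ depends only on $\kappa$. Insert this and average over $W_H$. Up to a
positive factor depending only on $\kappa$, the limit is
\begin{equation}\label{left}
\int\Psi^{(0)}_\nu(\zeta)\,V_{\ula,\ul}(\ph\nu)\,e^{-\kappa(\nu,\nu)/2}d\sigma_H(\nu),
\end{equation}
where
\begin{equation}\label{elem}
\Psi^{(0)}_\nu(\zeta)=\frac{\sum_{w\in W_H}(-1)^{l(w)}e^{\imath\<w\zeta,\nu\>}}
{\prod_\alpha\imath\alpha(\nu)}
\end{equation}
is the elementary Whittaker function of $H$.

{\it Step 3: the right side.} Let $s_{\un}$ be the product of the pull-backs of the
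lowest vector of $L(\Lambda_0)^*$. This section of $\CL^{\un}$ does not vanish at the
base point of $S$. Choose local coordinates at this point which are eigenfunctions of
the torus. For a non-zero section $s$, let $v(s)\in\IZ_{\ge0}^D$ be the
lexicographically least exponent in the Taylor series of $s/s_{\un}$. Then $v$ is a
valuation, $|v(s)|\le C\sum_jn_j$ \cite[\S1]{LM}, and a subspace of dimension $r$
takes exactly $r$ values. Consider
$$
\Sigma=\{(\Lambda,\un,v(s)):\ 0\ne s\in\Gamma(\Lambda,\un,\chi)
\text{ for some dominant }\chi\},
$$
where $\Lambda$ runs over all dominant integral weights with $d=0$.

By the Leibniz rule, $\Sigma$ is a semigroup. The weight $\chi$ is a linear function
$\chi(\Lambda,\un,v)$. The lowest vector of $L(\Lambda_0)^*$ is also an integrable
lowest vector for $\hat H$. Hence $s_{\un}$ lies in one of the spaces $\Gamma$, and
$(\Lambda,\un,0)\in\Sigma$ for all $\Lambda$ and $\un$. The group generated by
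$\Sigma$ is therefore the product of the lattice of parameters and a subgroup of
$\IZ^D$. Let $c_0$ be the inverse of the index of this subgroup, with $c_0=0$ if the
index is infinite. Let $\mathcal C$ be the closed convex cone spanned by $\Sigma$.

By \cite[Theorem 1.6]{KK}, in any closed pointed subcone of the relative interior of
$\mathcal C$, the semigroup contains all but finitely many points of the group it
generates. So the right side of \eqref{sum}, divided by $n^D$, tends to
$$
c_0\int_{\{v\,:\,(\Lambda^0,\ul,v)\in\mathcal C\}}A\big(\chi(\Lambda^0,\ul,v)\big)\,dv .
$$
The weights in this integral are dominant of level $\kappa$, and $\Lambda^0$ is an
affine function of $(\zeta,\ul)$. By Pr\'ekopa's theorem the integral, and hence
\eqref{left}, is non-negative and log-concave in $(\zeta,\ul)$.

Finally put $\zeta=\xi+\epsilon\rho_H$. As $\epsilon\to0$ we have
$\epsilon^{-N_H}\Psi^{(0)}_\nu(\zeta)\to e^{\imath\<\xi,\nu\>}$ boundedly. This
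proves the Proposition. $\Box$

\section{Functoriality for Whittaker functions}

In this Section $G$ and $H$ are arbitrary connected complex reductive groups, and
$\ph:H\to G$ is a homomorphism with $\ph(T_H)\subset T_G$. We first pass from volumes
to Whittaker functions, and then remove the Gaussian factor.

\begin{prop}\label{Gauss}
For every positive definite $W_H$-invariant form $\kappa$, the function
$$
I_\kappa(x)=\int_{\fa_H}\Psi^G_{\ph\nu}(x)\,e^{-\kappa(\nu,\nu)/2}d\sigma_H(\nu)
$$
is non-negative and log-concave on $\fa_G^*$.
\end{prop}

\proof Passing to finite covers, we may assume that each group is the product of a
simply connected semisimple group and a torus. Decompose a point of $\fa_G^*$ as
$x+z$, with $x$ semisimple and $z$ central. The variable $z$ enters only through the
factor $e^{\imath\<\ph^*z,\nu\>}$, and $\ph^*z$ is $W_H$-invariant. Apply
Proposition \ref{Pos} to the semisimple part of $G$, with three factors. By
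\eqref{three},
$$
J(\ph^*z,\ul)=\int e^{\<x,\la_3\>}\,(RI_{\kappa-|\ul|(\,,)_\ph})(x+z)\,\theta_{\ell_3}(dx).
$$
Fix $x$ and take $\la_3=\la(\ell_3)$ from Lemma \ref{Conc}. Divide by
$\int e^{\la_3}d\theta_{\ell_3}$, which does not depend on $(z,\ell_1,\ell_2)$, and
let $\ell_3\to0$. The Lemma applies because $|I_{\kappa'}|\le C\Psi_0$ and
$|I_{\kappa'}-I_{\kappa''}|\le o(1)\Psi_0$ as $\kappa''\to\kappa'$. We conclude that
\begin{equation}\label{RI}
(RI_{\kappa'})(x+z),\qquad\kappa'=\kappa-(\ell_1+\ell_2)(\,,)_\ph,
\end{equation}
is non-negative and log-concave in $(z,\ell_1,\ell_2)$ for small positive
$\ell_1,\ell_2$.

By the Feynman--Kac and Cameron--Martin formulas, \eqref{RI} equals
$$
e^{\<x,\la_1+\la_2\>+\ell_2|\la_1+\la_2|^2/2+\ell_1|\la_1|^2/2}\;
\IE\Big[e^{-\int_0^{\ell_1+\ell_2}U(x+\tilde b_s)ds}\,
I_{\kappa'}(x+z+\tilde b_{\ell_1+\ell_2})\Big].
$$
Here $\tilde b$ is a Brownian motion with drift $\la_1+\la_2$ up to time $\ell_2$,
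and with drift $\la_1$ afterwards. The logarithm of the first factor is affine in
$(\ell_1,\ell_2)$. So the expectation is also non-negative and log-concave.

Put $\la_j=nu_j$ and $\ell_j=\tau_j/n$ for $j=1,2$, with $u_j\in Q^\vee_+$, and let
$n\to\infty$. By dominated convergence the expectation tends to
$$
I_\kappa\big(x+z+\tau_1u_1+\tau_2(u_1+u_2)\big).
$$
This function is therefore non-negative and log-concave in $z$ and
$\tau_1,\tau_2>0$. Since $x$ is arbitrary, $I_\kappa$ is non-negative, and it is
log-concave on every translate of the subspace spanned by $u_1$, $u_2$ and the
centre. Every element of $Q^\vee$ has the form $u_1-u_2$. Hence $I_\kappa$ is
log-concave along a dense set of directions, and by continuity along all directions.
$\Box$

In the next Lemma all objects refer to $H$.

\begin{lem}\label{Bochner}
(i) A positive measure $K$ on $\fa^*$ with $\int\Psi_0\,dK<\infty$ is determined by
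the integrals $\int\Psi_\nu\,dK$, $\nu\in\fa$.

\noindent(ii) Let $F$ be a bounded continuous $W$-invariant function on $\fa$ such
that $(1+|\nu|^2)^{-n}F\in L^2(\sigma)$ for some $n$. Suppose that
$$
K_t(y)=\int F(\nu)\overline{\Psi_\nu(y)}g_t(\nu)d\sigma(\nu)\ge0
$$
for all $t>0$ and all $y$. Then $K_t\,dy$ converges vaguely as $t\to0$ to a positive
measure $K$, and $F(\nu)=\int\Psi_\nu\,dK$ for all $\nu\in\fa$.
\end{lem}

\proof (i) By the spectral formula for $p_t$, the given integrals determine
$\int e^{-t\CH}\psi\,dK$ for $\psi\in C_c^\infty$. Since
$|e^{-t\CH}\psi|\le C\Psi_0$, this tends to $\int\psi\,dK$ as $t\to0$.

(ii) The function $\vartheta_s=\CF^{-1}g_s$ is non-negative, by Proposition
\ref{Gauss} for the identity homomorphism. Put $c_s=\int g_sd\sigma$. As
$s\to\infty$ the measure $g_s\sigma/c_s$ tends to $\delta_0$. Hence
$\vartheta_s/c_s\to\Psi_0$ pointwise, and
$$
c_s^{-1}\int K_t\vartheta_s\,dy=c_s^{-1}\int Fg_tg_s\,d\sigma\to F(0).
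$$
Fatou's lemma gives $\int K_t\Psi_0\,dy<\infty$. So $\CF K_t$ is given by an
absolutely convergent integral, and by continuity
\begin{equation}\label{Kt}
\int\Psi_\nu(y)K_t(y)dy=g_t(\nu)F(\nu)\qquad\text{for all }\nu\in\fa .
\end{equation}

By the Plancherel theorem, $K_t=(1+\CH)^ne^{-t\CH}h$ for some $h\in L^2$. Thus $K_t$
converges to the distribution $K=(1+\CH)^nh$. This distribution is non-negative, so
it is a Radon measure and the convergence is vague.

It remains to show that no mass is lost in the limit. The kernel $p_t(y,\cdot)$ is
bounded by a Gaussian, and all derivatives of $U$ grow at most exponentially. By
interior parabolic estimates, all derivatives of $p_t(y,\cdot)$ have Gaussian decay.
Let $\psi_r=\psi(\cdot/r)$ be smooth cut-off functions increasing to $1$. Then
$(1+\CH)^n(\psi_rp_t(y,\cdot))\to(1+\CH)^np_t(y,\cdot)$ in $L^2$. Monotone
convergence now gives
$$
\int p_t(y,y')K(dy')=K_t(y).
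$$
Insert this in \eqref{Kt}. Tonelli's theorem at $\nu=0$, and then Fubini's theorem,
give $F(\nu)=\int\Psi_\nu\,dK$. $\Box$

\begin{te}\label{Main}
Let $\ph:H\to G$ be a homomorphism of connected complex reductive groups with finite
kernel.

\noindent(i) For every $x\in\fa_G^*$ there is a unique positive measure
$K_\ph(x,dy)$ on $\fa_H^*$ such that
\begin{equation}\label{main}
\Psi^G_{\ph\nu}(x)=\int_{\fa_H^*}\Psi^H_\nu(y)\,K_\ph(x,dy)
\end{equation}
for all $\nu\in\fa_H\otimes\IC$, the integral being absolutely convergent.

\noindent(ii) The measure $K_\ph(x,dy)\,dx$ on $\fa_G^*\times\fa_H^*$ is
log-concave.

\noindent(iii) The kernels compose: $K_{\ph\circ\ph'}=K_\ph K_{\ph'}$. If $\fa_H$
carries the inner product pulled back from $\fa_G$, then
$e^{-t\CH_G}K_\ph=K_\ph e^{-t\CH_H}$.

\noindent(iv) Suppose that the image of ${\rm Lie}(H)$ contains no non-zero ideal of
${\rm Lie}(G)$. Then $K_\ph$ has the density
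\begin{equation}\label{dens}
K_\ph(x,y)=\int_{\fa_H}\Psi^G_{\ph\nu}(x)\,\overline{\Psi^H_\nu(y)}\,d\sigma_H(\nu),
\end{equation}
which is real analytic, log-concave and strictly positive.
\end{te}

\proof Let $\iota$ be a Chevalley involution of $H$ acting by $-1$ on $\fa_H$. For
real $\nu$ we have $\overline{\Psi^H_\nu}=\Psi^H_{-\nu}$. Proposition \ref{Gauss},
applied to $(\ph,\iota):H\to G\times H$, shows that
$$
K_t(x,y)=\int\Psi^G_{\ph\nu}(x)\overline{\Psi^H_\nu(y)}\,g_t(\nu)\,d\sigma_H(\nu)
$$
is non-negative and log-concave in $(x,y)$. Since ${\rm Lie}(H)$ embeds in
${\rm Lie}(G)$, we have $m_G(\ph\nu)\ge m_H(\nu)$. The density of $\sigma_H$ is at
most a polynomial times $e^{\pi m_H(\nu)}$. So by \eqref{decay} the function
$F(\nu)=\Psi^G_{\ph\nu}(x)$ satisfies the hypotheses of Lemma \ref{Bochner}. This
proves (i) for real $\nu$.

By \eqref{Psi}, both sides of \eqref{main} are Fourier transforms in $\nu$ of finite
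positive measures. These measures therefore coincide. The one on the left has all
exponential moments, so \eqref{main} holds for complex $\nu$ as well.

By \eqref{Kt} we have $\int\Psi_0^H(y)K_t(x,y)dy=\Psi_0^G(x)$. Dominated convergence
then shows that $K_t\,dx\,dy$ tends vaguely to $K_\ph(x,dy)dx$, and (ii) follows. In
each identity of (iii) the two sides give the same integrals of Whittaker functions,
so they agree by Lemma \ref{Bochner}(i).

The kernel of the action of ${\rm Lie}(H)$ on ${\rm Lie}(G)/{\rm Lie}(H)$ is an ideal
of ${\rm Lie}(G)$. Under the hypothesis of (iv) the action is thus faithful, and
$m_G(\ph\nu)-m_H(\nu)\ge c|\nu|$ with $c>0$. By \eqref{rot} with small $\delta$, the
integral \eqref{dens} converges absolutely and locally uniformly in a complex
neighbourhood of $\fa_G^*\times\fa_H^*$. So it is analytic and equals
$\lim_{t\to0}K_t$. In particular it is non-negative, log-concave and not identically
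zero. The set where it is positive is open and convex, and it is dense by
analyticity. Hence it is the whole space. $\Box$

\begin{ex}
For $SL_2$ one has $\Psi_\nu(x)=2K_{\imath\alpha(\nu)}(2e^{-x/2})$, where we write
$x$ for $x_1$ and $K_{\imath\alpha(\nu)}$ is the Bessel function. For the diagonal
embedding, \eqref{main} is Macdonald's product formula, with kernel
$$
\tfrac12\exp\big(-e^{(y-x-x')/2}-e^{(x-x'-y)/2}-e^{(x'-x-y)/2}\big)\,dy .
$$
Its tropical limit is supported on the solutions of the triangle inequalities.
\end{ex}

\begin{ex}
Let $m,n\ge2$. Part (iv) applies to the tensor product $SL_m\times SL_n\to SL_{mn}$,
and to ${\rm Sym}^k:SL_n\to SL({\rm Sym}^k\IC^n)$ for $k\ge2$. Thus the Archimedean
analogs of the Kronecker coefficients, and of these plethysm coefficients, are
strictly positive log-concave functions.
\end{ex}

The Baxter operator of \cite{GLO2} has a positive kernel, and its eigenvalue is the
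standard local $L$-factor of $GL_n$. Functoriality extends this to every
representation of every dual group.

\begin{cor}
Let $r$ be an $n$-dimensional representation of $H$ with weights
$\mu_1,\ldots,\mu_n$, and let $s>0$. There is a unique positive kernel
$Q_{r,s}(x,dy)$ such that, for real $\nu$,
$$
\int\Psi^H_\nu(y)\,Q_{r,s}(x,dy)=\prod_{j=1}^n\Gamma(s-\imath\mu_j(\nu))\ \Psi^H_\nu(x).
$$
\end{cor}

\proof By Lemma \ref{Bochner}, the Gaussian $g_\ell$ on $\fa_{GL_n}$ is a positive
superposition of $GL_n$-Whittaker functions. By \cite{GLO2}, so is
$g_\ell(\nu)\prod_j\Gamma(s-\imath\nu_j)$. Apply Proposition \ref{Gauss} to
$(r,{\rm id},\iota):H\to GL_n\times H\times H$, integrate over this superposition,
and let $\ell\to0$. We find that
$F(\nu)=\prod_j\Gamma(s-\imath\mu_j(\nu))\Psi^H_\nu(x)$ satisfies the positivity
hypothesis of Lemma \ref{Bochner}. The growth hypothesis follows from \eqref{decay},
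since the Gamma factors are bounded. $\Box$

\section{From $\IR$ to the tropical semifield}

In this Section we show that the kernel of Theorem \ref{Main} degenerates to the
symplectic branching measure. This gives functoriality for the elementary Whittaker
functions \eqref{elem} as a limit of Archimedean functoriality.

For $x$ in the open dominant chamber and real $\nu$ one has
\begin{equation}\label{trop}
\lim_{\hbar\to\infty}\hbar^{-N}\Psi_{\nu/\hbar}(\hbar x)=\Psi^{(0)}_\nu(x);
\end{equation}
see \cite{GL} for $GL_n$ and \cite{Ch1}, \cite{Ch2} in general. For $\nu=0$ the
convergence is locally uniform in $x$, by log-concavity. By Harish-Chandra's formula,
$\Psi^{(0)}_\nu(x)/\Psi^{(0)}_0(x)$ is the Fourier transform of the invariant
probability measure on the coadjoint orbit $O_x$ of the compact form of $G$.

Let $\ph$ have finite kernel, and choose compact forms compatible with it. Push the
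invariant probability measure on $O_x$ forward by $\ph^*$, and then to the closed
dominant chamber of $H$. Denote the result by $P^{(0)}(x,dy)$. This is the normalized
Duistermaat--Heckman measure of \cite{He}. Its Archimedean counterpart is the
probability measure
$$
P(x,dy)=\Psi_0^G(x)^{-1}\Psi^H_0(y)\,K_\ph(x,dy).
$$

\begin{te}
Let $x$ be regular dominant. As $\hbar\to\infty$, the image of $P(\hbar x,\cdot)$
under $y\mapsto y/\hbar$ converges weakly to $P^{(0)}(x,\cdot)$.
\end{te}

\proof We first check that $P^{(0)}$ gives no mass to the walls. Take
$\xi\in W_Gx$ dominant for a positive system compatible with $\ph$. For a positive
root $\alpha$ of $H$, write $\ph(e_\alpha)=\sum_\beta c_\beta e_\beta$. Then
$\<\xi,\ph\alpha^\vee\>=\sum_\beta|c_\beta|^2\<\xi,\beta^\vee\>>0$, so $\ph^*\xi$ is
regular. By analyticity, the image of almost every point of $O_x$ is regular.

The measure $K^{(0)}(dy)=\Psi_0^{(0),G}(x)\,P^{(0)}(x,dy)/\Psi_0^{(0),H}(y)$ thus
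lives on the open chamber. By Harish-Chandra's formula it satisfies
\begin{equation}\label{elemfun}
\Psi^{(0),G}_{\ph\nu}(x)=\int\Psi^{(0),H}_\nu(y)\,K^{(0)}(dy).
\end{equation}

Let $\psi$ be a real smooth function with compact support in the open chamber of $H$.
Put
$$
F_\hbar(\nu)=\hbar^{-N_G}\Psi^G_{\ph\nu/\hbar}(\hbar x),\qquad
u_\hbar(\nu)=\hbar^{-N_H}\int\psi(y)\Psi^H_{\nu/\hbar}(\hbar y)dy .
$$
Let $\sigma_\hbar$ be obtained from $\sigma_H$ by replacing each
$\sinh\pi\alpha(\nu)$ with $\hbar\sinh(\pi\alpha(\nu)/\hbar)$, and let
$\sigma_\infty$ be its limit. The construction of $K_\ph$ and the Plancherel theorem
give
\begin{equation}\label{resc}
\hbar^{N_H-N_G}\int\psi(y/\hbar)K_\ph(\hbar x,dy)=
\int F_\hbar\,\overline{u_\hbar}\,d\sigma_\hbar .
\end{equation}

The local uniformity in \eqref{trop} implies
$\Psi^G_0(\hbar x+a\rho)\le C(\hbar+a)^{N_G}$ for $a\ge0$ and large $\hbar$. Together
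with \eqref{rot}, this bounds $|F_\hbar|^2d\sigma_\hbar/d\nu$ by a polynomial
independent of $\hbar$. Next, the norm of $(1+|\nu|^2)^nu_\hbar$ in
$L^2(\sigma_\hbar)$ equals the $L^2$-norm of
$(1-\Delta+2\hbar^2U(\hbar y))^n\psi$. This is bounded in $\hbar$ for each $n$,
because the potential tends to zero with all its derivatives on the support of
$\psi$. By the Cauchy--Schwarz inequality, the tails of the last integral in
\eqref{resc} are uniformly small.

So by \eqref{trop} the right side of \eqref{resc} converges to
$\int F_\infty\overline{u_\infty}\,d\sigma_\infty$, where $F_\infty$ and $u_\infty$
are formed with the elementary Whittaker functions. By \eqref{elemfun} and Fourier
inversion for anti-invariant functions, this equals $\int\psi\,dK^{(0)}$. Using
\eqref{trop} again at $\nu=0$, we see that the rescaled measures $P(\hbar x,\cdot)$
converge vaguely to $P^{(0)}$ on the open chamber. The limit has total mass one, so
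the convergence is weak. $\Box$

For Levi and diagonal embeddings, $K_\ph$ is an integral of $e^{-\mathcal W}$, where
$\mathcal W$ is a positive Laurent polynomial whose tropicalization cuts out the
branching polytope. Theorem \ref{Main} shows that two consequences of such a formula,
positivity and log-concavity, hold for every homomorphism. Whether a formula of this
kind exists in general remains open.

\begin{thebibliography}{GKLO}\small

\bibitem[Ba]{Ba} O.~Babelon, {\it Equations in dual variables for Whittaker
functions}, arXiv:math-ph/0307037.

\bibitem[BKK]{BKK} P.~Baumann, J.~Kamnitzer, A.~Knutson, {\it The Mirkovi\'c--Vilonen
basis and Duistermaat--Heckman measures}, Acta Math. 227 (2021); arXiv:1905.08460.

\bibitem[BK]{BK} A.~Berenstein, D.~Kazhdan, {\it Geometric and unipotent crystals
II}, Contemp. Math. 433 (2007).

\bibitem[BF]{BF} R.~Bezrukavnikov, M.~Finkelberg, {\it Equivariant Satake category
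and Kostant--Whittaker reduction}, Mosc. Math. J. 8 (2008).

\bibitem[Bo]{Bo} C.~Borell, {\it Convex measures on locally convex spaces}, Ark. Mat.
12 (1974).

\bibitem[BL]{BL} H.~Brascamp, E.~Lieb, {\it On extensions of the Brunn--Minkowski and
Pr\'ekopa--Leindler theorems}, J. Funct. Anal. 22 (1976).

\bibitem[CS]{CS} W.~Casselman, J.~Shalika, {\it The unramified principal series of
$p$-adic groups II}, Compositio Math. 41 (1980).

\bibitem[Ch1]{Ch1} R.~Chhaibi, {\it Littelmann path model for geometric crystals,
Whittaker functions on Lie groups and Brownian motion}, thesis, arXiv:1302.0902.

\bibitem[Ch2]{Ch2} R.~Chhaibi, {\it Whittaker processes and Landau--Ginzburg
potentials for flag manifolds}, arXiv:1504.07321.

\bibitem[vDE]{vDE} J.~F.~van Diejen, E.~Emsiz, {\it Difference equation for the
Heckman--Opdam hypergeometric function and its confluent Whittaker limit}, Adv. Math.
285 (2015).

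\bibitem[GKLO]{GKLO} A.~Gerasimov, S.~Kharchev, D.~Lebedev, S.~Oblezin, {\it On a
Gauss--Givental representation of quantum Toda chain wave function}, Int. Math. Res.
Not. (2006).

\bibitem[GL]{GL} A.~Gerasimov, D.~Lebedev, {\it Representation theory over tropical
semifield and Langlands correspondence}, arXiv preprint, November 2010.

\bibitem[GLO1]{GLO1} A.~Gerasimov, D.~Lebedev, S.~Oblezin, {\it New integral
representations of Whittaker functions for classical Lie groups}, arXiv:0705.2886.

\bibitem[GLO2]{GLO2} A.~Gerasimov, D.~Lebedev, S.~Oblezin, {\it Baxter operator and
Archimedean Hecke algebra}, Comm. Math. Phys. 284 (2008).

\bibitem[Giv]{Giv} A.~Givental, {\it Stationary phase integrals, quantum Toda
lattices, flag manifolds and the mirror conjecture}, Amer. Math. Soc. Transl. Ser. 2,
180 (1997).

\bibitem[He]{He} G.~Heckman, {\it Projections of orbits and asymptotic behavior of
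multiplicities for compact connected Lie groups}, Invent. Math. 67 (1982).

\bibitem[Kac]{Kac} V.~Kac, {\it Infinite dimensional Lie algebras}, 3rd ed.,
Cambridge University Press, 1990.

\bibitem[vdK]{vdK} W.~van der Kallen, {\it Steinberg modules and Donkin pairs},
Transform. Groups 6 (2001).

\bibitem[KK]{KK} K.~Kaveh, A.~Khovanskii, {\it Newton--Okounkov bodies, semigroups of
integral points, graded algebras and intersection theory}, Ann. of Math. 176 (2012).

\bibitem[Ki]{Ki} F.~Kirwan, {\it Convexity properties of the moment mapping III},
Invent. Math. 77 (1984).

\bibitem[Ku]{Ku} S.~Kumar, {\it Kac--Moody groups, their flag varieties and
representation theory}, Progr. Math. 204, Birkh\"auser, 2002.

\bibitem[La]{La} T.~Lam, {\it Whittaker functions, geometric crystals, and quantum
Schubert calculus}, arXiv:1308.5451.

\bibitem[LM]{LM} R.~Lazarsfeld, M.~Musta\c t\u a, {\it Convex bodies associated to
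linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem[Ma]{Ma} O.~Mathieu, {\it Formules de caract\`eres pour les alg\`ebres de
Kac--Moody g\'en\'erales}, Ast\'erisque 159--160 (1988).

\bibitem[OC]{OC} N.~O'Connell, {\it Directed polymers and the quantum Toda lattice},
Ann. Probab. 40 (2012).

\bibitem[Ok]{Ok} A.~Okounkov, {\it Brunn--Minkowski inequality for multiplicities},
Invent. Math. 125 (1996).

\bibitem[Ri]{Ri} K.~Rietsch, {\it A mirror symmetric solution to the quantum Toda
lattice}, arXiv:0705.3202.

\bibitem[STS]{STS} M.~Semenov-Tian-Shansky, {\it Quantization of open Toda lattices},
Encyclopaedia Math. Sci. 16, Springer, 1994.

\bibitem[Sh]{Sh} T.~Shintani, {\it On an explicit formula for class-1 Whittaker
functions on $GL_n$ over $p$-adic fields}, Proc. Japan Acad. 52 (1976).

\bibitem[Wa]{Wa} N.~Wallach, {\it The spherical Whittaker inversion theorem and the
quantum non-periodic Toda lattice}, arXiv:2303.11256.

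\end{thebibliography}
\end{document}
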